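\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\imag}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nodd}{N_{\mathrm{odd}}}

\begin{document}
\title[Simple critical zeros of modular $L$-functions]{On the proportion of simple critical zeros of $L$-functions associated to primitive cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that more than $1/24$ of the zeros of the $L$-function of a holomorphic primitive cusp form of even weight and square-free level are simple and lie on the critical line. We evaluate the mollified second moment with a mollifier of length $T^{1/4-\eps}$ without assuming the Ramanujan--Selberg conjecture, and we show that each multiple zero counted by Levinson's method causes a definite loss in Levinson's inequality.
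\end{abstract}
\maketitle

\section{Introduction}

\subsection{Cusp forms and their $L$-functions}
Throughout the paper
\[
f(z)=\sum_{n\ge1}\lambda_f(n)n^{(k-1)/2}e^{2\pi inz}
\]
is a fixed primitive cusp form of even weight $k$, square-free level $N$ and trivial character. Implied constants may depend on $f$. Put
\[
L(f,s)=\sum_{n\ge1}\frac{\lambda_f(n)}{n^s},\qquad
L_\infty(s)=\Big(\frac{\sqrt N}{2\pi}\Big)^s\Gamma\Big(s+\frac{k-1}2\Big).
\]
For an entire function $F$ we write $F^*(s)=\overline{F(1-\bar s)}$. By the functional equation there is a constant $\epsilon_f$ of modulus one such that the entire function $\xi(s)=\epsilon_fL_\infty(s)L(f,s)$ satisfies $\xi^*=\xi$.

Let $\mu_f(n)$ and $\Lambda_f(n)$ be the Dirichlet coefficients of $1/L(f,s)$ and $-L'/L(f,s)$. We use Deligne's bound $|\lambda_f(n)|\le\tau(n)$, and the following consequence of Rankin--Selberg theory (see \cite[Proposition 2.3]{RS}):
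\begin{equation}\label{eq:RS}
\sum_{n\le x}\frac{\Lambda_f(n)^2}{n}\sim\frac12\log^2x .
\end{equation}

\subsection{The zeros}
Let $N_f(T)\sim\pi^{-1}T\log T$ be the number of non-trivial zeros of $L(f,s)$ with ordinate in $(0,T]$. Let $N_{f,0}(T)$ count those on the critical line, and let $N_{f,0}^*(T)$ count those that are also simple. Define
\[
\kappa_f=\liminf_{T\to\infty}\frac{N_{f,0}(T)}{N_f(T)},\qquad
\kappa_f^*=\liminf_{T\to\infty}\frac{N^*_{f,0}(T)}{N_f(T)} .
\]

\subsection{Mollifiers}
For large $T$ set $\cL=2\log T$ and $\sigma_R=\frac12-R/\cL$. Given $\nu>0$ and real polynomials $P,Q$ with $P(0)=0$ and $P(1)=1$, let
\[
V(s)=Q\Big(-\frac1{\cL}\frac d{ds}\Big)L(f,s),\qquad
\psi(s)=\sum_{n\le T^\nu}\frac{\mu_f(n)}{n^s}P\Big(\frac{\log(T^\nu/n)}{\log T^\nu}\Big).
\]
The method of Levinson \cite{Lev} and Conrey \cite{Con} turns the mean square of $V(\sigma_R+it)\psi(\frac12+it)$ into a lower bound for $\kappa_f$. The bound improves as $\nu$ grows.

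\subsection{Known proportions}
Hafner \cite{Haf} proved that $\kappa_f>0$ in level one. Bernard \cite{Ber} evaluated the mean square for $\nu<(1-2\theta)/(4+2\theta)$, where $\theta=7/64$ is the Kim--Sarnak exponent. K\"uhn, Robles and Zeindler \cite{KRZ} refined his mollifier. They obtained $\kappa_f\ge0.02976$, and $\kappa_f\ge0.06938$ if $\theta=0$. Here $\theta$ refers to the Maass forms in a spectral expansion, so Deligne's bound for $f$ does not remove it. Andersen and Thorner \cite{AT} reached $\nu<\frac14-\frac\theta2$, which gives $\kappa_f>0.0696$, and $\kappa_f>0.0896$ if $\theta=0$. The importance of the choice of $Q$ for short mollifiers is explained in \cite{CFKLT}.

These works do not count simple zeros. The argument of Heath-Brown \cite{HB} and Selberg requires $Q$ to be linear, and with the available mollifiers a linear $Q$ gives no positive bound; see \cite[\S5]{KRZ}. Other methods produce infinitely many simple zeros, with lower bounds that are small powers of $T$ \cite{CG,Boo,dF,PC}. Under the Riemann hypothesis for $L(f,s)$, Milinovich and Ng \cite{MN} found at least $T(\log T)^{-\eps}$ of them. For $\zeta(s)$, the unconditional form of Montgomery's argument \cite{Mon} due to Claude, Alp\"oge and Furman \cite{AF} shows that two thirds of the zeros are simple and critical. In degree two the corresponding bound is $2-\frac{13}6<0$.

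\subsection{The new proportions}
\begin{theorem}\label{thm:main}
Unconditionally,
\[
\kappa_f^*\ge0.0418>\frac1{24}\qquad\text{and}\qquad\kappa_f\ge0.0892 .
\]
\end{theorem}

The first bound is the main result. Theorem \ref{thm:mean} below also makes the computer-optimized bound $\kappa_f>0.0896$ of \cite{AT} unconditional for our $f$. The expected value $\kappa_f^*=1$ remains out of reach, and we have not been able to show that all the critical zeros we detect are simple.

\subsection{Proof techniques}
The proof has three steps.

First we remove $\theta$ from the range of $\nu$. As in the work of Good \cite{Goo}, we expand a product of two copies of $f$ in the spectrum of the Laplacian. Most of the loss from exceptional eigenvalues is absorbed by a large sieve inequality of Deshouillers and Iwaniec \cite{DI}. The rest is absorbed by the triple products. To estimate them we regroup an integral of four forms as a matrix coefficient of a Hecke operator, a device used by Michel and Venkatesh \cite{MV}. The resulting range matches that of \cite{BBLR} for the twisted fourth moment of $\zeta(s)$.

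Next we keep the terms that are normally discarded from Littlewood's lemma and from the inequality of the arithmetic and geometric means. For general $Q$, Levinson's method detects zeros of odd order. We prove that each detected zero of order at least three adds at least $0.585$ to the discarded terms.

Finally, the rank--trace inequality of \cite{AF} bounds the number of such zeros from above.

\section{Results}

\begin{theorem}\label{thm:mean}
Fix $0<\nu<\frac14$ and $R\in\R$, and put $q(x)=e^{Rx}Q(x)$. Then
\[
\frac1T\int_T^{2T}|V(\sigma_R+it)\psi(\tfrac12+it)|^2\,dt=c(R)+o(1),
\]
where
\begin{equation}\label{eq:cR}
c(R)=\frac{q(0)^2+q(1)^2}2+\frac2\nu\int_0^1q^2\int_0^1P'^2+\frac\nu2\int_0^1q'^2\int_0^1P^2 .
\end{equation}
\end{theorem}

Put $\cN=T\cL/2\pi$, so that $N_f(2T)-N_f(T)\sim\cN$. Among the distinct critical zeros with ordinate in $(T,2T]$, let $\Nodd$ count those of odd order and let $N_1$ count the simple ones.

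\begin{theorem}\label{thm:lev}
We have $\Nodd\ge(0.0892-o(1))\cN$ and
\[
0.415\,\Nodd+0.585\,N_1\ge(0.081-o(1))\cN .
\]
\end{theorem}

\begin{theorem}\label{thm:rank}
We have
\[
\Nodd\le\frac{31}{22}N_1+\Big(\frac{28}{363}+o(1)\Big)\cN .
\]
\end{theorem}

\subsection{Smoothing and shifts}
We work with the weights $w(t)=\exp(-K\log^2(t/t_0))$ on $(0,\infty)$, where $K,t_0>0$ are fixed. Their Mellin transforms $\widetilde w$ are entire and have Gaussian decay in vertical strips. Let
\[
I(\alpha,\beta)=\int_0^\infty w(t/T)L(f,\tfrac12+\alpha+it)L(f,\tfrac12+\beta-it)|\psi(\tfrac12+it)|^2\,dt .
\]

\begin{lemma}\label{lem:shift}
Let $\nu<\frac14$. Uniformly for $\alpha,\beta\ll\cL^{-1}$ we have $I(\alpha,\beta)=c(\alpha,\beta)\widetilde w(1)T+o(T)$, where
\[
c(\alpha,\beta)=1+\frac{1-T^{-2(\alpha+\beta)}}{\nu(\alpha+\beta)\log T}\,\frac{\partial^2}{\partial x\,\partial y}\Big[T^{-\nu(\beta x+\alpha y)}\int_0^1P(x+u)P(y+u)\,du\Big]_{x=y=0}.
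\]
\end{lemma}

To deduce Theorem \ref{thm:mean}, apply $Q(-\cL^{-1}\partial_\alpha)Q(-\cL^{-1}\partial_\beta)$ at $\alpha=\beta=-R/\cL$, using Cauchy's formula as in \cite{You,Ber}. This proves the theorem with the weight $w(t/T)$. The sharp cutoff follows by positivity, because the indicator function of $[1,2]$ lies between two finite linear combinations of such weights whose integrals are arbitrarily close.

\section{Preliminary tools}

\subsection{Shifted convolution sums}
Let $(u_j)$ be an orthonormal basis of Maass cusp forms on $\Gamma_0(q)$ for the measure $y^{-2}dx\,dy$, with
\[
u_j(z)=\sqrt y\sum_{h\ne0}\rho_j(h)K_{it_j}(2\pi|h|y)e^{2\pi ihx}.
\]
We call $u_j$ exceptional if $it_j=\theta_j\in(0,\frac12)$. We quote three estimates. By \cite[Theorem 2]{DI}, for $H,K\ge1$,
\begin{equation}\label{eq:LS}
\sum_{|t_j|\le K}\frac1{\cosh\pi t_j}\Big|\sum_{h\le H}\rho_j(h)\Big|^2\ll\Big(K^2+\frac Hq\Big)H^{1+\eps},
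\end{equation}
and the analogous bound holds for the continuous spectrum. By \cite[Theorem 7]{DI}, for $A,H,X\ge1$,
\begin{equation}\label{eq:DI7}
\sum_{q\le A}\ \sum_{j\text{ exc.}}X^{4\theta_j}\Big|\sum_{h\le H}\rho_j(h)\Big|^2\ll(AH)^\eps(A+H+H^{1/2}X)H .
\end{equation}
Lastly, the Hecke eigenvalues of a Maass newform of bounded level and spectral parameter $t$ satisfy Iwaniec's bound \cite[Proposition 19.6]{DFI}
\begin{equation}\label{eq:Iw}
\sum_{n\le x}|\lambda(n)|^2\ll x^{1+\eps}(1+|t|)^\eps .
\end{equation}

For $A\ge1$ let $\cP(A)$ be the set of coprime pairs $(a,b)$ with $A/2<ab\le A$ and $p^2\nmid ab$ for all $p\mid N$. The function
\[
\Phi_{a,b}(z)=(ab)^{k/2}y^kf(az)\overline{f(bz)}
\]
is invariant under $\Gamma_0(Nab)$. Inner products involving it are taken at this level.

\begin{lemma}\label{lem:triple}
We have
\[
\sum_{(a,b)\in\cP(A)}\ \sum_{j\text{ \rm exc.}}A^{\theta_j}|\langle\Phi_{a,b},u_j\rangle|^2\ll A^{2+\eps}.
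\]
\end{lemma}

\begin{proof}
Let $\phi$ be the lift of $f$ to $\mathbf G=\mathrm{SL}_2(\R)$. It is bounded, and so are its Lie derivatives. With $d_y=\operatorname{diag}(y^{1/2},y^{-1/2})$ we have $\Phi_{a,b}(x)=\phi(d_ax)\overline{\phi(d_bx)}$.

Put $e^\varrho=A^{1/2}$, and let $\mathcal C$ be the operator that averages over hyperbolic circles of radius $\varrho$. Its eigenvalue on an exceptional $u_j$ is
\[
\frac1{2\pi}\int_0^{2\pi}(\cosh\varrho+\sinh\varrho\cos\varphi)^{\theta_j-1/2}\,d\varphi\ge e^{\varrho(\theta_j-1/2)}.
\]
By Bessel's inequality the inner sum in the lemma is at most $A^{1/2}\|\mathcal C\Phi_{a,b}\|^2$. Let $\mathbb E$ denote the mean over a congruence quotient of $\mathbf G$, and put $\phi_g(x)=\phi(xg)\overline{\phi(x)}$. Up to a volume factor $O(A^{1+\eps})$, the quantity $\|\mathcal C\Phi_{a,b}\|^2$ is the average of
\begin{equation}\label{eq:regroup}
\mathbb E\,\Phi_{a,b}(xg)\overline{\Phi_{a,b}(x)}=\mathbb E\,\phi_g(d_ax)\overline{\phi_g(d_bx)}
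\end{equation}
over $g=d_{\sqrt A}^{-1}k_\varphi d_{\sqrt A}$, where $k_\varphi\in\mathrm{SO}(2)$ is the rotation by $\varphi$. So it suffices to show that these averages sum to $O(A^{1/2+\eps})$ over $\cP(A)$.

Write $a=a_0a'$ and $b=b_0b'$ with $a_0,b_0\mid N$ and $n=a'b'$ prime to $N$. The functions $F_1(x)=\phi_g(d_{a_0}x)$ and $F_2(x)=\phi_g(d_{b_0}x)$ live on $\Gamma_0(N^2)\backslash\mathbf G$. The right side of \eqref{eq:regroup} is $\mathbb E(\mathcal T_nF_1\cdot\overline{F_2})$, where $\mathcal T_n$ averages over the double coset of $\operatorname{diag}(a',b')$. In terms of the unitarily normalized Hecke operators,
\[
\mathcal T_n=n^{-1/2}\prod_{p\mid n}\Big(1+\frac1p\Big)^{-1}\sum_{d^2\mid n}\frac{\mu(d)}dT_{n/d^2}.
\]

Decompose $F_1$ and $F_2$ spectrally. The constants contribute $|\mathbb E\phi_g|^2$. Since $\mathbb E\phi_g$ is the matrix coefficient of a lowest weight vector in the discrete series of weight $k$, we have $|\mathbb E\phi_g|^2\ll(1+\sinh^2\varrho\sin^2\varphi)^{-k}$. The average of this over $\varphi$ is $O(A^{-1/2})$, and $\cP(A)$ has $O(A^{1+\eps})$ elements.

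On any other constituent, with Casimir eigenvalue $\Omega$, the absolute values of the eigenvalues of $\mathcal T_n$ for $n\le A$ sum to $O(A^{1/2+\eps}(1+|\Omega|)^\eps)$. This follows from \eqref{eq:Iw}, Deligne's bound or the divisor bound, according to the type of the constituent. The $F_i$ have norm $O(1)$, and their images under the Casimir operator have norm $\ll A^{O(1)}$. By H\"older's inequality the factor $(1+|\Omega|)^\eps$ therefore costs only $A^{O(\eps)}$. Each $n$ arises from $O(A^\eps)$ pairs, and the lemma follows.
\end{proof}

For $h\ge1$ and $y>0$ put
\[
S_{a,b}(h,y)=\sum_{am-bn=h}\lambda_f(m)\lambda_f(n)(ambny^2)^{(k-1)/2}e^{-2\pi(am+bn)y}.
\]

\begin{lemma}\label{lem:conv}
For $A,H\ge1$ and $\delta>0$,
\[
\sum_{(a,b)\in\cP(A)}\Big|\sum_{h\le H}\frac{S_{a,b}(h,\delta/h)}{\sqrt h}\Big|
\ll\big(AH(\delta+\delta^{-1})\big)^\eps\Big(\frac{AH}\delta\Big)^{1/2}\Big(A+H+\frac{H^{1/2}}{A^{1/4}\delta^{1/2}}\Big)^{1/2}.
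\]
\end{lemma}

\begin{proof}
The $h$-th Fourier coefficient of $\Phi_{a,b}$ is $\sqrt{ab}\,yS_{a,b}(h,y)$. Expanding $\Phi_{a,b}$ spectrally and taking $y=\delta/h$, we get
\[
\sqrt{ab\delta}\sum_{h\le H}\frac{S_{a,b}(h,\delta/h)}{\sqrt h}=\sum_j\langle\Phi_{a,b},u_j\rangle K_{it_j}(2\pi\delta)\sum_{h\le H}\rho_j(h)+(\text{continuous spectrum}).
\]
For real $t$ we have $K_{it}(2\pi\delta)\ll\delta^{-\eps}(1+|t|)e^{-\pi|t|/2}$. For each fixed $l$ the function $\Delta^l\Phi_{a,b}$ is bounded uniformly in $a,b$, so its norm is $O(A^{1/2+\eps})$. By Cauchy's inequality and \eqref{eq:LS} in dyadic ranges of $t$, the non-exceptional spectrum contributes $\ll(AH/\delta)^\eps((A+H)H)^{1/2}$ to the right side. This is acceptable after summation over $\cP(A)$.

For exceptional $u_j$ we have
\[
K_{\theta_j}(2\pi\delta)\ll\delta^{-\theta_j-\eps}\le\delta^{-\eps}A^{\theta_j/2}X^{2\theta_j},\qquad X=\max(1,A^{-1/4}\delta^{-1/2}).
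\]
Apply Cauchy's inequality to the sum over $(a,b)$ and $j$, and then use Lemma \ref{lem:triple} and \eqref{eq:DI7}. Each level occurs $O(A^\eps)$ times, so this gives the stated bound.
\end{proof}

\subsection{The cost of a multiple zero}
For $w=y+i\alpha$ with $0<\alpha<\pi$ define
\[
p_w^\pm(x)=\frac{\sin\alpha}{\cosh(x-y)\pm\cos\alpha},\qquad \omega(x)=\frac1{2(\cosh x+1)} .
\]
Then
\begin{equation}\label{eq:masses}
\int_\R p_w^+=2\alpha,\qquad\int_\R p_w^-=2(\pi-\alpha),\qquad\int_\R\omega=1 .
\end{equation}
Let $W$ and $Z$ be multisets in the strip $0<\imag w<\pi$, and let $\ell$ and $\cH$ be real functions on $\R$. We assume that the counting functions of $W$ and $Z$, and the integrals of $|\ell|$ and $\cH$ over $[-x,x]$, grow at most polynomially. We also assume that
\begin{equation}\label{eq:H}
\cH\ge(\ell-1.69)_+,\qquad\cH\ge\tfrac12(\ell-1.53)_++0.45\,(1.21-\ell)_+ .
\end{equation}
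Let $\vartheta$ and $\mathfrak m$ be given by
\begin{equation}\label{eq:theta}
\vartheta'=\omega*\ell+\sum_{w\in Z}p_w^--\sum_{w\in W}p_w^-,\qquad
\mathfrak m=\frac1\pi\Big(\omega*\cH+\sum_{w\in Z}p_w^-+\sum_{w\in W}p_w^+\Big).
\end{equation}
In \S5, $\vartheta$ will be the phase in Levinson's method and $\mathfrak m$ the density of the discarded terms.

\begin{lemma}\label{lem:local}
Suppose that $\vartheta'(0)=\vartheta''(0)=0\le\vartheta'''(0)$. Let $0<Y\le\log24$. If $Y<\log24$, suppose also that $\vartheta(Y)-\vartheta(0)=\pi$ or $\vartheta(0)-\vartheta(-Y)=\pi$. Then
\[
\int_{-Y}^Y\mathfrak m(x)\,dx\ge0.585 .
\]
\end{lemma}

\begin{proof}
Assume that the integral is less than $0.585$.

\emph{Step 1. A change of variable.} Put $\tau=\tanh(x/2)$ and $r=\tanh(Y/2)\le0.92$. To a point $w$ attach $\zeta=\coth(\bar w/2)=u+iv$, so that $v>0$. Then
\[
p_w^-(x)\,dx=\frac{2v\,d\tau}{|1-\tau\zeta|^2},\qquad p_w^+(x)\,dx=\frac{2v\,d\tau}{|\tau-\zeta|^2}.
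\]
With $u=\tanh(y/2)$ we also have $\omega(x-y)\,dx\,dy=(1-\tau u)^{-2}d\tau\,du$, and we regard $\ell$ and $\cH$ as functions of $u$. Let $\mu_0$ be the measure $du/2$ on $(-1,1)$. Let $\mu_Z$ and $\mu_W$ put mass $v$ at each point $\zeta$ coming from $Z$ and $W$ respectively. With $\rho=\ell\mu_0+\mu_Z$,
\begin{equation}\label{eq:dtheta}
\frac{d\vartheta}{d\tau}=2\int\frac{d(\rho-\mu_W)(\zeta)}{|1-\tau\zeta|^2}.
\end{equation}
Denote the points coming from $W$ by $\zeta_j=u_j+iv_j$, and put $m=\int d\rho$ and $m_i=\int u^i\,d\rho$. Since $|1-\tau\zeta|^{-2}=1+2u\tau+(3u^2-v^2)\tau^2+\cdots$, the hypothesis at $0$ gives
\begin{equation}\label{eq:moments}
\sum_jv_j=m,\qquad\sum_jv_ju_j=m_1,\qquad\sum_jv_ju_j^2\le m_2+\frac13\sum_jv_j^3 .
\end{equation}

Define
\[
J(\mu)=\frac2\pi\int_{-r}^r\!\int\frac{d\mu(\zeta)\,d\tau}{|1-\tau\zeta|^2},\qquad\Psi=\sum_j\frac{v_j}{|\zeta_j|^2+0.29}.
\]
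The mean of $|\tau-\zeta|^2$ over $|\tau|\le r$ is $|\zeta|^2+r^2/3$, and $r^2/3<0.29$. So Jensen's inequality gives
\begin{equation}\label{eq:start}
\int_{-Y}^Y\mathfrak m\ge J(\cH\mu_0+\mu_Z)+\frac{4r}\pi\Psi .
\end{equation}
A point of $Z$ contributes $2\varphi/\pi$ to $J(\mu_Z)$, where $0<\varphi<\pi$ and $\cot\varphi=(1-r^2|\zeta|^2)/(2rv)$. By our assumption $\varphi<1$. Hence $r|\zeta|<1$ and $\varphi\ge\frac12\tan\varphi$. This proves the first of the inequalities
\begin{equation}\label{eq:Jlow}
J(\mu_Z)\ge\frac{2r}\pi\int(1+r^2u^2)\,d\mu_Z,\qquad J(\mu)\ge\frac{4r}\pi\int(1+r^2u^2)\,d\mu .
\end{equation}
The second holds for every positive measure $\mu$ on $(-1,1)$, by direct integration.

\emph{Step 2. The case $r<0.92$.} For $l>0$ put $\rho_l=(\ell-l)_+\mu_0+\mu_Z$. We claim that if $r<0.92$, then
\begin{equation}\label{eq:stop}
J(\rho_l)\ge g_l(r):=1+\frac2\pi\arctan(lr)-\frac l\pi\log\frac{1+r}{1-r}.
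\end{equation}
By symmetry we may assume that $\vartheta(Y)-\vartheta(0)=\pi$. Put $\varpi=(l-\ell)_+\mu_0+\mu_W$, so that $\rho-\mu_W=l\mu_0+\rho_l-\varpi$. Integrating \eqref{eq:dtheta} gives
\[
\pi\le lY+\pi J(\rho_l)-2\Theta,\qquad\Theta=\int_0^r\!\int\frac{d\varpi(\zeta)\,d\tau}{|1-\tau\zeta|^2}.
\]
It remains to prove $\Theta\ge\arctan(lr)$, and we may assume that $\Theta<\pi/2$. Let $D_l$ be the mass of $\rho_l$. By \eqref{eq:moments}, $\varpi$ has mass $l+D_l$, and $\int u\,d\varpi=\int u\,d\rho_l\ge-D_l/r$. The point $\zeta_j$ contributes to $\Theta$ an acute angle with tangent $rv_j/(1-ru_j)$. The tangent is superadditive and satisfies $\tan x\ge x$. With Cauchy's inequality this gives
\[
\tan\Theta\ge\int\frac{r\,d\varpi}{1-ru}\ge\frac{r(l+D_l)^2}{l+2D_l}\ge lr ,
\]
which proves \eqref{eq:stop}.

The function $g_l$ is decreasing and concave on $(0,1)$, and $g_{1.69}(0.7)>0.61$. So \eqref{eq:H}, \eqref{eq:start} and \eqref{eq:stop} exclude $r\le0.7$.

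From now on $r>0.7$. Let $D$ be the mass of $\rho_{1.53}$, and put
\[
D_2=\int u^2\,d\rho_{1.53},\qquad E=\int(1.21-\ell)_+\,d\mu_0,\qquad M=0.51+D_2 .
\]
By \eqref{eq:H}, \eqref{eq:start} and \eqref{eq:Jlow},
\begin{equation}\label{eq:split}
\int_{-Y}^Y\mathfrak m\ge0.21\,J(\rho_{1.53})+\frac{4r}\pi\,\mathcal E,\qquad\mathcal E=\Psi+0.29D+0.142D_2+0.45E .
\end{equation}
The measure $\rho-\rho_{1.53}+(1.21-\ell)_+\mu_0$ has a density between $1.21$ and $1.53$ with respect to $\mu_0$. Therefore
\begin{equation}\label{eq:band}
1.21\le m-D+E\le1.53,\qquad|m_1|\le0.08+\sqrt{DD_2}+E,\qquad m_2\le M .
\end{equation}

\emph{Step 3. Lower bounds for $\Psi$.} We claim that
\begin{equation}\label{eq:Psi}
\Psi\ge\frac{m^2}{cm^3+0.29m+M}
\end{equation}
holds with $c=4/3$ in all cases, and with $c=1$ if $3m_1^2\le mM$. We may assume that $m>0$. Cauchy's inequality and \eqref{eq:moments} give \eqref{eq:Psi} with $\frac43\sum v_j^3$ in place of $cm^3$. This proves the first claim. It also proves the second if every $v_j\le0.9m$, since then $\sum v_j^3\le0.73m^3$.

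Otherwise $v_1=m/(1+q)$, say, with $0\le q<1/9$. Put $\bar u=m_1/m$. Cauchy's inequality, applied to $v_1(u_1-\bar u)=-\sum_{j\ne1}v_j(u_j-\bar u)$, gives
\[
(u_1-\bar u)^2\le\frac qm\sum_jv_j(u_j-\bar u)^2\le q\Big(\frac Mm+\frac{m^2}3-\bar u^2\Big).
\]
Since $\bar u^2\le M/3m$, it follows that $u_1^2\le(\frac23+\frac43q)M/m+\frac23qm^2$. Keeping only the first term of $\Psi$, we find
\[
\frac m\Psi\le(1+q)(u_1^2+0.29)+\frac{m^2}{1+q}\le m^2+0.29+\frac Mm-q\Big(0.8\frac Mm+0.15m^2-0.29\Big).
\]
The last bracket is positive because $M\ge0.51$. This proves the claim.

\emph{Step 4. Proof that $\mathcal E\ge\frac12$.} By \eqref{eq:Psi}, for every real $\eta$,
\[
\Psi\ge2\eta m-\eta^2(cm^3+0.29m+0.51+D_2).
\]
We always take $0\le\eta\le3/8$, so that $\eta^2<0.142$. Write $\chi_c(m)=cm+0.29/m+0.51/m^2$. This function has derivative at most $c$, and it is increasing in the ranges where it is used below.

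(i) Let $m\le1.1$. Use $c=4/3$ and $E\ge1.21-m$. For $m\le\frac12$, the choice $\eta=1/4$ gives $\mathcal E\ge0.512-m^3/12>\frac12$. For $\frac12\le m\le1.1$, the choice $\eta=3/8$ gives $\mathcal E\ge0.472+0.259m-\frac3{16}m^3$. This is concave and exceeds $\frac12$ at both endpoints.

(ii) Let $m>1.1$ and $3m_1^2\le mM$. Use $c=1$. For $m\le\frac43$, the choice $\eta=3/8$ gives $\mathcal E\ge0.709m-\frac9{64}m^3-0.072$, which is again concave and exceeds $\frac12$ at both endpoints. For $m\ge\frac43$ take $\eta=1/2m$. By \eqref{eq:band} we have $\chi_1(m)\le\chi_1(1.53)+D<1.94+D$. Hence $\mathcal E\ge1-\frac14\chi_1(m)+0.29D>\frac12$.

(iii) Let $m>1.1$ and $3m_1^2>mM$. Use $c=4/3$ and $\eta=0.3/m$. Since $\chi_{4/3}(m)\le2.45+\frac43D$,
\[
\mathcal E\ge0.379+0.17D+0.067D_2+0.45E\ge0.379+0.45\big(0.43\sqrt{DD_2}+E\big).
\]
This exceeds $\frac12$ if $E\ge0.27$. If $E<0.27$, then \eqref{eq:band} and Cauchy's inequality give
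\[
0.08+\sqrt{DD_2}+E\ge\sqrt{\tfrac13(0.94+D)(0.51+D_2)}\ge0.39+0.57\sqrt{DD_2}.
\]
So $0.43\sqrt{DD_2}+E\ge0.31$, and again $\mathcal E>\frac12$.

\emph{Step 5. Conclusion.} If $r=0.92$, the right side of \eqref{eq:split} is at least $2r/\pi>0.585$. If $0.7<r<0.92$, it is at least $2r/\pi+0.21g_{1.53}(r)$. This is concave in $r$, and it exceeds $0.585$ at both endpoints because $g_{1.53}(0.7)>0.67$ and $g_{1.53}(0.92)>0$. Either case contradicts our assumption.
\end{proof}

\section{Evaluation of the shifted mean value integral $I(\alpha,\beta)$}

We prove Lemma \ref{lem:shift}. By the maximum principle we may assume that $|\alpha+\beta|\gg\cL^{-1}$.

\subsection{The approximate functional equation}
Put $G(z)=e^{z^2}(1-4z^2/(\alpha+\beta)^2)$ and
\[
\mathcal A_{\alpha,\beta}(t)=\frac1{2\pi i}\int_{(1)}\frac{G(z)}z\Big(\frac{\sqrt Nt}{2\pi}\Big)^{2z}L(f,\tfrac12+\alpha+z+it)L(f,\tfrac12+\beta+z-it)\,dz .
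\]
In $I(\alpha,\beta)$ we may replace the product of the two $L$-functions by
\begin{equation}\label{eq:AFE}
\mathcal A_{\alpha,\beta}(t)+\Big(\frac{\sqrt Nt}{2\pi}\Big)^{-2(\alpha+\beta)}\mathcal A_{-\beta,-\alpha}(t),
\end{equation}
with an error $O(T^{\nu+\eps})$. To see this, start from the exact formula \cite[Lemma 1]{Ber}, which has ratios of gamma factors in place of the powers of $\sqrt Nt/2\pi$. Move the contour to $\real z=\eps$ and apply Stirling's formula, whose relative error has a factor $1/t$. Then use $|\psi|^2\ll T^{\nu+\eps}$ and the standard bound $\int_{-U}^U|L(f,\sigma+it)|^2dt\ll U^{1+\eps}$ for $\sigma\ge\frac12$.

Opening $|\psi|^2$ and the Dirichlet series in \eqref{eq:AFE} produces terms with the oscillating factor $(am/bn)^{-it}$, where $a,b\le T^\nu$.

\subsection{The diagonal terms}
The terms with $am=bn$ are evaluated for every $\nu<1$ in \cite[Proposition 4]{Ber}; see also \cite[Proposition 3.3]{AT}. After the $z$-contour is moved past $0$, they give
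\[
\int_0^\infty w(t/T)\Big\{\Sigma(\alpha,\beta)+\Big(\frac{\sqrt Nt}{2\pi}\Big)^{-2(\alpha+\beta)}\Sigma(-\beta,-\alpha)\Big\}\,dt+o(T).
\]
Here the arithmetic sum $\Sigma$ is bounded and does not depend on the weight. The quoted evaluation is $\Sigma(\alpha,\beta)+T^{-2(\alpha+\beta)}\Sigma(-\beta,-\alpha)=c(\alpha,\beta)+o(1)$. So the diagonal gives the main term of Lemma \ref{lem:shift}.

\subsection{The off-diagonal terms}
We show that the terms with $am\ne bn$ contribute $O(T^{3/4+\nu+O(\eps)})$. We treat the first term of \eqref{eq:AFE}. The second is handled in the same way, with $w(t)t^{-2(\alpha+\beta)}$ in place of $w(t)$.

We take out the greatest common divisor of $a$ and $b$, bound the coefficients of $\psi$ by $T^\eps$, and split $ab$ dyadically. This reduces us to pairs $(a,b)\in\cP(A)$ with $A\le T^{2\nu}$. The integral over $t$ produces
\[
T^{1+2z}\,W\Big(T\log\frac{am}{bn}\Big),\qquad W(y)=\int_0^\infty w(t)t^{2z}e^{-ity}\,dt .
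\]
The function $W$ and its derivatives decay rapidly. From here on, implied constants may grow polynomially in $z$, which is harmless because of $G(z)$.

Terms with $mn>T^{2+\eps}$ are negligible, as one sees by moving $z$ to the right. So are terms with $|\log(am/bn)|>T^{-1+\eps}$. We may therefore restrict to $|am-bn|\le H=A^{1/2}T^{2\eps}$, and then move $z$ to the line $\real z=\eps$. By symmetry it suffices to bound
\[
\mathcal O=T\sum_{(a,b)\in\cP(A)}\Big|\sum_{1\le h\le H}\ \sum_{am-bn=h}\frac{\lambda_f(m)\lambda_f(n)}{(am)^{1/2+\alpha+z}(bn)^{1/2+\beta+z}}W\Big(\pm T\log\frac{am}{bn}\Big)\Big|.
\]

Put $v=(am+bn)/h$, $z'=2z+\alpha+\beta$ and $U(y)=y^{-1-z'}W(\pm2/y)$. By Taylor's formula for $v>\sqrt T$, and by the decay of $W$ otherwise, the factor multiplying $\lambda_f(m)\lambda_f(n)$ is
\[
\Big(\frac{hT}2\Big)^{-1-z'}(1-v^{-2})^{(k-1)/2}\,U(v/T)+O\big(T^{-1}(am+bn)^{-1-\eps}\big).
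\]
By the divisor bound, the error contributes $O(H)$ to $\mathcal O$.

With $s'=1+z'-s$, the Mellin transform of $U$ is
\[
\widetilde U(s)=2^{-s'}\Gamma(s')e^{\mp i\pi s'/2}\,\widetilde w(s-\alpha-\beta).
\]
It is holomorphic for $\real s\le1$ and has Gaussian decay. Hence
\[
\varphi(\delta)=\frac1{2\pi i}\int_{(1)}\frac{(2\pi)^{s+k-1}\widetilde U(s)}{\Gamma(s+k-1)}\,\delta^s\,ds
\]
converges, satisfies $\varphi(\delta)\ll\min(\delta,\delta^{1/4})$, and gives
\[
U(y)=\int_0^\infty\varphi(\delta)(\delta y)^{k-1}e^{-2\pi\delta y}\frac{d\delta}\delta .
\]
Since $4ambn=h^2(v^2-1)$, it follows that
\[
\sum_{am-bn=h}\lambda_f(m)\lambda_f(n)(1-v^{-2})^{(k-1)/2}U(v/T)=2^{k-1}\int_0^\infty\varphi(T\delta)S_{a,b}(h,\delta/h)\frac{d\delta}\delta .
\]
Partial summation in $h$ and Lemma \ref{lem:conv} now give
\begin{align*}
\mathcal O&\ll H+T^{O(\eps)}\int_0^\infty|\varphi(T\delta)|(\delta+\delta^{-1})^\eps\Big(\frac A\delta\Big)^{1/2}(A+\delta^{-1/2})^{1/2}\frac{d\delta}\delta\\
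&\ll T^{O(\eps)}(AT)^{1/2}(A+T^{1/2})^{1/2}\ll T^{3/4+\nu+O(\eps)}.
\end{align*}
This is $o(T)$ for small $\eps$. Lemma \ref{lem:shift} and Theorem \ref{thm:mean} follow.

\section{Counting the zeros}

\subsection{Levinson's inequality with a remainder}
We prove Theorem \ref{thm:lev}. In \S6 we find $\nu<\frac14$, $P$ and $Q$ such that
\begin{equation}\label{eq:choice}
\begin{gathered}
Q(x)+Q(1-x)=1,\qquad Q(0)>1-10^{-5},\\
c(8)<c_+:=0.4896\,e^8,\qquad c(-8)<c_-:=1.158 .
\end{gathered}
\end{equation}
Put
\[
\cV=Q\Big(\frac12-\frac1\cL\frac d{ds}\Big)\xi,\qquad V_1=\frac{\cV}{\epsilon_fL_\infty}.
\]
Then $\cV$ is entire and $\cV+\cV^*=\xi$. For $t\asymp T$ and bounded $\sigma$, Stirling's formula shows that $V_1-V$ is a combination of finitely many functions $\cL^{-j}L^{(j)}(f,s)$ with coefficients $O(1/\cL)$. So Theorem \ref{thm:mean} also holds for $V_1$, and $V_1(s)=Q(0)L(f,s)(1+O(1/\cL))$ on $\sigma=10$.

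We use the coordinates
\[
s=\frac12+\frac8{\pi\cL}(\alpha+ix),
\]
in which the lines $\sigma=\sigma_8$ and $\sigma=\sigma_{-8}$ are $\alpha=-\pi$ and $\alpha=\pi$. Let $\mathcal Z$ be the multiset of zeros of $\cV$ with $T<t<2T$ and $\sigma_8<\sigma<10$. We may assume that $T$ and $2T$ are not ordinates of zeros. Let $n_+$ and $n_0$ count the elements of $\mathcal Z$ with $\alpha>0$ and $\alpha=0$, and put
\[
\mathcal K=\cN-2n_+-2n_0 .
\]

\emph{The zeros detected.} On the critical line write $\cV/\cV^*=e^{i\vartheta(x)}$ with $\vartheta$ real analytic, so that $\xi=\cV(1+e^{-i\vartheta})$. By the argument principle, $\vartheta$ increases by $2\pi(\mathcal K+n_0)+o(\cN)$ as $t$ runs over $[T,2T]$. For each odd multiple of $\pi$ in this range of values, take the infimum of the points at which $\vartheta$ exceeds it. At such a point $\vartheta$ crosses the level upwards, to an odd order. We discard the at most $n_0$ of these points at which $\cV$ vanishes, and those whose ordinate is within $\log T$ of $T$ or $2T$.

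At least $\mathcal K-o(\cN)$ points remain. Each is a zero of $L(f,s)$ whose order is the order of the crossing. Let $\Gamma$ be the set of those that are not simple. Then
\begin{equation}\label{eq:Gamma}
\Nodd\ge\mathcal K-o(\cN),\qquad|\Gamma|\ge\mathcal K-N_1-o(\cN),
\end{equation}
and $\vartheta'(\gamma)=\vartheta''(\gamma)=0\le\vartheta'''(\gamma)$ for $\gamma\in\Gamma$.

\emph{The discarded terms.} For $T\le t\le2T$ define $a(t)$ and $b(t)$ by
\[
c_-e^{2a}=|V_1(\sigma_{-8}+it)\psi(\tfrac12+it)|^2,\qquad c_+e^{2b}=|V_1(\sigma_8+it)\psi(\tfrac12+it)|^2 .
\]
For large $T$ both $e^{2a}$ and $e^{2b}$ have mean at most $1$. Put
\[
\mathfrak h(y)=e^{2y}-1-2y\ge0,\qquad\cH=\frac{\mathfrak h(b)+0.45\,\mathfrak h(a)}{2\pi}.
\]
Then $\int\mathfrak h(a)\le-2\int a$, and likewise for $b$. We apply Littlewood's lemma to $V_1$ and to $\psi$. We drop the non-negative terms from the zeros of $\psi$, and in the case of $a$ also those from the zeros of $V_1$. This gives
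\begin{align}
\frac1{2\pi^2}\int\mathfrak h(b)\,dx+\sum_{\mathcal Z}2\Big(1+\frac\alpha\pi\Big)&\le\frac\cN8\Big(\log\frac{c_+}{Q(0)^2}+o(1)\Big),\label{eq:Lb}\\
\frac1{2\pi^2}\int\mathfrak h(a)\,dx&\le\frac\cN8\Big(\log\frac{c_-}{Q(0)^2}+o(1)\Big),\label{eq:La}
\end{align}
where the integrals are over $T\le t\le2T$. Here $\log c_+<8-0.71416$ and $\log c_-<0.14670$.

From \eqref{eq:Lb} we get $\mathcal K\ge0.0892\,\cN$ for large $T$, which proves the first assertion of the theorem. Adding $0.45$ times \eqref{eq:La} to \eqref{eq:Lb}, we get
\begin{equation}\label{eq:rem}
\mathcal K\ge0.081\,\cN+\frac1\pi\int\cH\,dx+\sum_{\mathcal Z,\ \alpha<0}\frac{2(\pi-|\alpha|)}\pi+\sum_{\mathcal Z,\ \alpha>0}\frac{2\alpha}\pi .
\end{equation}

\emph{A formula for $\vartheta'$.} Let $W$ and $Z$ be the multisets of points $x+i\alpha$ with $0<\alpha<\pi$ at which $\cV$ and $\cV^*$ vanish, respectively. Thus $Z$ is the reflection of the zeros of $\cV$ with $-\pi<\alpha<0$. Let $\pi\ell(x)$ be the value of $\log|\cV/\cV^*|$ on $\alpha=\pi$.

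The function $\cV$ has order one, uniformly in $T$, and $\log|\cV(10+iT)|\ge-O(T)$. By Jensen's formula, the number of its zeros in the strip with $|t|\le U$ is $\ll(T+U)^{O(1)}$, and so is the integral of $|\ell|$ over that range. Since $\log|\cV/\cV^*|$ vanishes on $\alpha=0$, the Poisson--Jensen formula for the strip $0<\alpha<\pi$ represents it in terms of $\ell$, $Z$ and $W$. Taking the normal derivative on $\alpha=0$ gives exactly the formula for $\vartheta'$ in \eqref{eq:theta}.

We now check \eqref{eq:H}. For $T\le t\le2T$, Stirling's formula gives, uniformly,
\[
\ell=\ell_*+\frac{a-b}\pi+o(1),\qquad\ell_*=\frac1\pi\Big(8+\frac12\log\frac{c_-}{c_+}\Big)=1.4102\ldots .
\]
For $z\ge-1$ we have $\mathfrak h(y)\ge2zy-\mathfrak e(z)$, where $\mathfrak e(z)=(1+z)\log(1+z)-z$. So for $-0.45\le\eta\le1$,
\[
\cH\ge\eta(\ell-\ell_*)-\delta_\eta-o(1),\qquad\delta_\eta=\frac{\mathfrak e(-\eta)+0.45\,\mathfrak e(\eta/0.45)}{2\pi}.
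\]
One computes $\delta_1<0.271$, $\delta_{1/2}<0.058$ and $\delta_{-0.45}<0.086$. Together with $\cH\ge0$, these give \eqref{eq:H} for large $T$. Outside $T\le t\le2T$ we set $\cH=1+|\ell|$, so that \eqref{eq:H} holds everywhere.

\emph{Conclusion.} For $\gamma\in\Gamma$, let $Y_\gamma$ be the least $Y>0$ for which
\[
Y=\log24,\qquad\text{or}\quad\vartheta(\gamma+Y)-\vartheta(\gamma)=\pi,\qquad\text{or}\quad\vartheta(\gamma)-\vartheta(\gamma-Y)=\pi .
\]
The intervals $(\gamma-Y_\gamma,\gamma+Y_\gamma)$ are disjoint. Indeed, suppose that those of $\gamma<\gamma'$ meet. Then they have a common point $x\in[\gamma,\gamma']$, and $\vartheta(\gamma')-\pi<\vartheta(x)<\vartheta(\gamma)+\pi$. This is impossible, because $\vartheta(\gamma')\ge\vartheta(\gamma)+2\pi$.

By Lemma \ref{lem:local}, the integral of $\mathfrak m$ over the union of these intervals is at least $0.585|\Gamma|$. The kernels decay exponentially, so the zeros and the values of $\cH$ outside $T\le t\le2T$ contribute $o(1)$ to this integral. By \eqref{eq:masses}, the rest contributes at most the sum of the last three terms of \eqref{eq:rem}. Hence, by \eqref{eq:Gamma},
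\[
\mathcal K\ge0.081\,\cN+0.585(\mathcal K-N_1)-o(\cN).
\]
Since $\mathcal K\le\Nodd+o(\cN)$, this proves Theorem \ref{thm:lev}.

\subsection{An upper bound for the zeros of odd order}
We prove Theorem \ref{thm:rank}, following the method of \cite{AF}. Let $\mathbf P$ and $\mathbf Q$ be Hermitian matrices. Suppose that $\mathbf P$ is positive semidefinite of rank at most $r$, and that $\mathbf Q$ has at most $b$ positive eigenvalues. Then \cite[Lemma 3.2]{AF} states that
\begin{equation}\label{eq:ranktrace}
r\ge2\tr\mathbf P+4\tr\mathbf Q-4b-\|\mathbf P+\mathbf Q\|_{\mathrm{HS}}^2 .
\end{equation}

Put $B=(1-\eps)\log T$. Let $0\le\eta\le1$ be a smooth function supported in $[0,B]$ and equal to $1$ on $[1,B-1]$, with each derivative bounded independently of $T$. For the points $\tau_j=2\pi j/B$ in $[T+\sqrt T,2T-\sqrt T]$ define
\[
F_j(z)=\frac1B\int_\R\eta(y)e^{i(z-\tau_j)y}\,dy,\qquad
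\mathcal G_{jl}=\sum_\rho F_j(\gamma_\rho)\overline{F_l(\bar\gamma_\rho)} .
\]
The sum runs over the non-trivial zeros $\rho=\frac12+i\gamma_\rho$, with multiplicity. Zeros with ordinate outside $(T,2T]$ contribute $O(T^{-10})$ to each entry, and we may ignore them.

Let $\mathbf P$ be the part of $\mathcal G$ that comes from the simple critical zeros, and let $\mathbf Q$ be the rest. By Bessel's inequality, $\sum_j|F_j(t)|^2\le1$ for real $t$. So $\mathbf P$ is positive semidefinite, and its rank and trace are at most $N_1$. Each multiple critical zero, and each pair $\rho\ne1-\bar\rho$, contributes a Hermitian matrix with at most one positive eigenvalue. Counting multiplicities, we see that $\mathbf Q$ has at most $\frac12(\cN-\Nodd)+o(\cN)$ positive eigenvalues.

By the explicit formula \cite[Theorem 5.12]{IK}, $\mathcal G_{jl}=\int_\R F_j(t)\overline{F_l(t)}\mathcal D(t)\,dt$, where
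\[
\mathcal D(t)=\frac1\pi\real\frac{L_\infty'}{L_\infty}(\tfrac12+it)-\frac1\pi\real\sum_{n\le e^B}\frac{\Lambda_f(n)}{n^{1/2+it}} .
\]
The first term contributes $(1+o(1))\cN$ to the trace. Summing a geometric series gives $\sum_j\int|F_j(t)|^2n^{-it}\,dt\ll1$ for $2\le n\le e^B$, so the second term contributes $O(\sqrt T)$. Thus $\tr\mathcal G\sim\cN$.

With negligible error we may replace $\mathcal D(t)$ by $\mathcal D_1(t)=\chi(t/T)\mathcal D(t)$, where $0\le\chi\le1$ is smooth, equals $1$ on $[1,2]$ and is supported in $[1-\eps,2+\eps]$. The map $(x_j)\mapsto\sum x_jF_j$ from $\ell^2$ to $L^2(\R)$ has squared norm at most $2\pi/B$. Its values have spectrum in $[0,B]$. So, with $\widehat{\mathcal D}_1(y)=\int\mathcal D_1(t)e^{ity}\,dt$,
\[
\|\mathcal G\|_{\mathrm{HS}}^2\le\frac1{B^2}\int_\R(B-|y|)_+|\widehat{\mathcal D}_1(y)|^2\,dy+o(\cN).
\]
The frequencies $0$ and $\pm\log n$ are $\gg T^{-1+\eps}$ apart, so the cross terms are negligible. By \eqref{eq:RS} the right side is
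\[
\frac{2\pi T}{B^2}\Big(\frac{B\log^2T}{\pi^2}+\frac1{2\pi^2}\cdot\frac{B^3}6\Big)(1+O(\eps))=\Big(\frac{13}6+O(\eps)\Big)\cN .
\]
Now apply \eqref{eq:ranktrace} to $\frac{10}{11}\mathbf P$ and $\frac{10}{11}\mathbf Q$. We obtain
\[
N_1\ge\frac{40}{11}\cN-\frac{20}{11}N_1-2(\cN-\Nodd)-\frac{100}{121}\cdot\frac{13}6\cN-O(\eps\cN).
\]
Rearranging and letting $\eps\to0$ proves Theorem \ref{thm:rank}.

\section{Numerical evaluations}

It remains to verify \eqref{eq:choice}. In the spirit of \cite{CFKLT}, we let $Q$ approximate a step function. We first evaluate \eqref{eq:cR} with
\[
\nu=\frac14,\qquad P(x)=\frac{4x+x^2}5,\qquad Q(x)=\frac1{1+e^{24x-12}} .
\]
Then $Q(x)+Q(1-x)=1$ and $Q(0)>1-10^{-5}$. Also $\int_0^1P'^2=\frac{76}{75}$ and $\int_0^1P^2=\frac{113}{375}$.

For $R=8$, extend the integrals of $q^2$ and $q'^2$ to $\R$ and substitute $y=1-Q(x)$. They become beta integrals, and
\[
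8\int_\R q^2=\frac{2\pi}{9\sqrt3}\,e^8,\qquad\frac18\int_\R q'^2=\frac23\cdot\frac{2\pi}{9\sqrt3}\,e^8 .
\]
Therefore
\[
c(8)\le\frac{1+e^{-8}}2+\frac{2\pi}{9\sqrt3}\Big(\frac{76}{75}+\frac23\cdot\frac{113}{375}\Big)e^8<0.48959\,e^8 .
\]

For $R=-8$ we have $q(0)^2+q(1)^2\le1$ and $8\int_0^1q^2\le\frac12$. Moreover
\[
q'^2=64e^{-16x}(1-y)^2(1+3y)^2\le64e^{-16x}(1+4y),\qquad\int_\R e^{-16x}y\,dx=\frac{\pi e^{-8}}{12\sqrt3}.
\]
Hence $\frac18\int_0^1q'^2<0.5017$, and
\[
c(-8)<\frac12+\frac{38}{75}+0.5017\cdot\frac{113}{375}<1.1579 .
\]
All these inequalities are strict. They remain true when $\nu$ is slightly smaller than $\frac14$ and $Q$ is replaced by a polynomial with the same symmetry that is close to it in $C^1[0,1]$. This proves \eqref{eq:choice}.

Inserting Theorem \ref{thm:rank} into Theorem \ref{thm:lev} gives
\[
\frac{N_1}{\cN}\ge\frac{0.081-0.415\cdot\frac{28}{363}}{0.585+0.415\cdot\frac{31}{22}}-o(1)=0.04187\ldots-o(1).
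\]
Summing this bound and the first bound of Theorem \ref{thm:lev} over dyadic intervals proves Theorem \ref{thm:main}.

\end{document}
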